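\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\vep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\FB}{\mathfrak{B}}
\newcommand{\BG}{\mathbf{G}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[Heat transfer with arbitrary wall temperatures]{Heat transfer for the Boltzmann equation in a channel with arbitrary wall temperatures: uniqueness and the sharp slip expansion}
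\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hard sphere gas fills the gap between two diffusely reflecting plates with temperatures $\theta_0$ and $\theta_1$. For small $|\theta_1-\theta_0|$ and small Knudsen number $\vep$, Duan, Liu, Yang and Zhang constructed a steady solution within $O(\vep^{1+\alpha})$, $\alpha<1/2$, of the Navier--Stokes approximation with temperature jump and Knudsen layers. We remove the restriction on the temperatures and obtain the optimal error $O(\vep^2)$. We also prove that, for small $\vep$, this solution is nonnegative and is the only nonnegative solution of unit mass bounded by a multiple of $(1+|v|)^{-k}$, $k>6$. No bound on that multiple and no closeness to equilibrium are assumed. Uniqueness rests on a scale-invariant inequality between the entropy flux and the entropy production.
\end{abstract}
\maketitle

\section{Introduction}

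\subsection{Problem settings}
Consider a gas between two plates at rest, placed at $x=0$ and $x=1$ and kept at different positive temperatures. By reflection we may take $\theta_0<\theta_1$. A steady state with Knudsen number $\vep$ solves
\begin{equation}\label{BE}
v_1\partial_xF=\vep^{-1}Q(F,F),\qquad x\in(0,1),\ v\in\R^3 .
\end{equation}
We write the hard sphere operator in the symmetric form $Q(f,g)=Q^+(f,g)-\frac12(f\nu[g]+g\nu[f])$, where
\[
Q^+(f,g)=\frac12\int_{\R^3}\int_{\mathbb S^2}|v-v_*|f(v')g(v_*')\dd\mathbf e\dd v_*,\qquad
\nu[f]=2\pi\int_{\R^3}|v-v_*|f(v_*)\dd v_*,
\]
and $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\mathbf e$. At the wall $x=i\in\{0,1\}$, a velocity is \emph{incoming} if $(-1)^iv_1>0$. Diffuse reflection requires, for incoming $v$,
\begin{equation}\label{BC}
F(i,v)=\mu_i(v)\int_{(-1)^iv_{*1}<0}F(i,v_*)|v_{*1}|\dd v_*,\qquad \mu_i=\frac{e^{-|v|^2/2\theta_i}}{2\pi\theta_i^2}.
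\end{equation}
The mass is normalized by
\begin{equation}\label{mass}
\int_0^1\int_{\R^3}F\dd v\dd x=1.
\end{equation}

Fix $k>6$ and put $\jv=(1+|v|^2)^{1/2}$. A \emph{solution} is a distributional solution with $\jv^kF\in L^\infty$. The condition $k>6$ makes the energy flux absolutely convergent. A solution is Lipschitz in $x$ for almost every $v$, and its five \emph{fluxes} $\int v_1(1,v,|v|^2/2)F\dd v$ do not depend on $x$. Condition \eqref{BC} says exactly that $\int v_1F\dd v=0$ and that the incoming part of $F(i,\cdot)$ is a multiple of $\mu_i$.

\subsection{CNS approximation}
Let $M_{[\rho,u,\theta]}=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$ and $\mu=M_{[1,0,1]}$. For a Maxwellian $M$, let $L^2_M$ be the space with inner product $(f,g)_M=\int fg/M\dd v$. Set $\CL_M=-2Q(M,\cdot)$, and let $\mathbb P_M$ be the orthogonal projection onto $\operatorname{Ker}\CL_M=\operatorname{span}\{M,vM,|v|^2M\}$. We call $f$ \emph{microscopic} if $\int(1,v,|v|^2)f\dd v=0$. For such $f$ one has \cite{Grad}
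\begin{equation}\label{gap}
(\CL_Mf,f)_M\ge c\,(\jv f,f)_M .
\end{equation}
The inverse $\CL_M^{-1}$ is always taken on microscopic functions. The function $\CG=\CL_\mu^{-1}\big(v_1\frac{|v|^2-5}2\mu\big)$ is $v_1$ times a radial function. Put $\CG_\theta=\theta^{-5/2}\CG(v/\sqrt\theta)$. The heat conductivity is
\[
\kappa(\theta)=\frac12\int v_1|v|^2\CG_\theta\dd v=\bar\kappa\sqrt\theta,\qquad\bar\kappa>0 .
\]
For a gas at rest, the compressible Navier--Stokes (CNS) system reduces to
\begin{equation}\label{NS}
\rho\theta=P\ \text{(a constant)},\qquad(\kappa(\theta)\theta')'=0,\qquad\int_0^1\rho\dd x=1 .
\end{equation}
With a solution of \eqref{NS} we associate
\begin{equation}\label{CE}
\begin{gathered}
\CM=M_{[\rho,0,\theta]},\qquad G=-\CL_\CM^{-1}(v_1\partial_x\CM)=-\theta'\CG_\theta,\\
F_2=\CL_\CM^{-1}\big(Q(G,G)-v_1\partial_xG\big)+\varrho(x)\CM,
\end{gathered}
\end{equation}
where $\varrho$ is chosen so that $\int v_1^2F_2\dd v=0$. The inverses exist because $\CM$ and $G$ have constant fluxes.

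\subsection{Slip boundary condition}
The boundary conditions for \eqref{NS} are those derived by Coron \cite{Coron} and used in \cite{DLYZ}. Let $\CF$ solve the Milne problem
\begin{equation}\label{Milne}
v_1\partial_y\CF+\CL_\mu\CF=0\quad(y>0),\qquad\CF(0)|_{v_1>0}=\CG,\qquad\int v_1\CF\dd v=0 .
\end{equation}
As $y\to\infty$ it tends to $\CF_\infty=(c_\rho+c_T\frac{|v|^2-3}2)\mu$, with $c_T>0$ (see the Appendix). The temperature jump conditions are
\begin{equation}\label{jump}
\rho(i)\big(\theta(i)-\theta_i\big)=(-1)^i\vep c_T\theta'(i),\qquad i=0,1 .
\end{equation}
With $\CB=\CF-\CF_\infty$, the Knudsen layers are
\begin{equation}\label{layers}
\FB_i=(-1)^i\frac{\theta'(i)}{\theta_i^{5/2}}\,\CB\Big(\frac{\rho(i)|x-i|}\vep,\frac{((-1)^iv_1,v_2,v_3)}{\sqrt{\theta_i}}\Big).
\end{equation}

\subsection{Main result}
Let $(\rho,\theta)$ be the solution of \eqref{NS}, \eqref{jump} given by Lemma \ref{lemNS}, and set
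\[
F^a=\CM+\vep G+\vep\FB_0+\vep\FB_1+\vep^2F_2 .
\]
We use the weight and the norm
\[
w(v)=\jv^ke^{\gamma|v|^2},\qquad\|f\|=\operatorname*{ess\,sup}_vw|f| .
\]

\begin{theorem}\label{main}
Let $0<\underline\theta<\overline\theta<\infty$, $k>6$ and $0\le\gamma<1/(2\overline\theta)$. There are $\vep_0,\sigma,C>0$, depending only on these numbers, such that the following holds for $\underline\theta\le\theta_0<\theta_1\le\overline\theta$ and $0<\vep\le\vep_0$.

\noindent{\rm(i)} Problem \eqref{BE}--\eqref{mass} has exactly one solution $F^\vep\ge0$ with $\jv^kF^\vep\in L^\infty$.

\noindent{\rm(ii)} Write $F^\vep=F^a+\vep^2F_R$. Then, for all $x\in[0,1]$,
\begin{equation}\label{est}
\|F_R(x)\|+\frac{\|(I-\mathbb P_\CM)F_R(x)\|}{\vep+e^{-\sigma\min(x,1-x)/\vep}}\le C|\theta_1-\theta_0| .
\end{equation}

\noindent{\rm(iii)} The order $\vep^2$ is optimal: for any fixed $\theta_0<\theta_1$, $\liminf_{\vep\to0}\sup_x\|F_R(x)\|>0$.
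\end{theorem}

\begin{remark}
Theorem 1.1 of Duan, Liu, Yang and Zhang \cite{DLYZ} requires $|\theta_1-\theta_0|$ to be small. Its remainder has order $\vep^{1+\alpha}$ with $\alpha<1/2$, its uniqueness statement concerns solutions of that form, and it does not assert nonnegativity. The ansatz $F^a$ is taken from \cite{DLYZ}, apart from a bounded radial element of $\operatorname{Ker}\CL_\CM$ in $F_2$, which affects none of (i)--(iii).
\end{remark}

\begin{remark}
Particles that leave the hot wall and do not collide give $F^\vep(x,v)\ge c_\vep e^{-|v|^2/2\theta_1}$ for all $x$ when $-v_1\ge|v|/2\ge1$. Hence no weight with $\gamma>1/(2\theta_1)$ is possible. Also $F^\vep(x)\notin L^2_\CM$ wherever $\theta(x)\le\theta_1/2$. Thus the space used in \cite{DLYZ} does not contain the solution when the temperature ratio is large.
\end{remark}

We now place the theorem among earlier results; \cite{EM} is a survey. Esposito, Lebowitz and Marra \cite{ELM1,ELM2} justified the CNS limit in a slab, with higher order corrections, when the temperature gap, the wall velocity and the force are small. Small temperature variation is also assumed in the theory for general domains \cite{EGKM,Medina}, in the derivation of the ghost effect \cite{EGMW}, and in recent work on non-isothermal Couette flow \cite{CZ}. For arbitrary temperatures, Arkeryd and Nouri \cite{AN} proved that weak $L^1$ solutions exist in a slab, without uniqueness or asymptotics. Evans and Pilakoutas \cite{EP} allow large temperature variation in a different model, in which a bulk thermostat dominates the collisions. We know of no earlier proof of the CNS limit of \eqref{BE}--\eqref{mass} for arbitrary temperatures. Nor do we know a uniqueness theorem for $\theta_0\ne\theta_1$ without a size condition on the solution. Theorem \ref{main} does not cover unbounded $L^1$ solutions.

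The proof has two parts. For existence, we freeze the Maxwellian at each point and reduce the linearized equation to the linearized Fourier law, which is invertible for all temperatures. Large velocities are split off as in \cite{Caf,GMM}. For uniqueness, we note that the entropy flux of any solution is monotone and varies by a factor of at most $\theta_1/\theta_0$. Together with Lemma \ref{lemD}, this forces the solution into the hydrodynamic regime. The use of entropy production to exclude concentration in a slab goes back to Arkeryd and Nouri; see \cite{AN}.

Section \ref{s2} concerns the collision operator and Section \ref{s3} the approximate solution. Section \ref{s4} treats the linear problem, and Section \ref{s5} gives a priori estimates for arbitrary nonnegative solutions. The theorem is proved in Section \ref{s6}.

\emph{Notations.} We write $|f|_p$ for the $L^p(\R^3_v)$ norm and $\|g\|_*=\|g/\jv\|$. At a wall, $\|f\|_\inc$ is the norm $\|\cdot\|$ of the incoming part of $f$. The stretched variable is $y=x/\vep\in[0,L]$ with $L=1/\vep$. The walls are $y_0=0$ and $y_1=L$, and
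\[
\omega(y)=\vep+e^{-\sigma\min(y,L-y)},\qquad\delta=\theta_1-\theta_0 .
\]
A set of Maxwellians is compact if $(\rho,u,\theta)$ ranges over a compact subset of $(0,\infty)\times\R^3\times(0,\infty)$. Constants $c,C>0$ are independent of $\vep$, of $\theta_0,\theta_1\in[\underline\theta,\overline\theta]$, and of the solution considered. We write $a\sim b$ for $cb\le a\le Cb$.

\section{Estimates on collision operators}\label{s2}

\subsection{Pointwise estimates}
Here $M$ ranges over a compact set of Maxwellians with $2\gamma\theta<1$. Write $\CL_M=\nu-K$, where $\nu=\nu[M]\sim\jv$ and $Kf=2Q^+(M,f)-M\nu[f]$. Carleman's representation (see \cite{Vil}) is
\begin{equation}\label{Carl}
Q^+(f,g)(v)=2\int_{\R^3}\frac{f(v+a)}{|a|}\int_{a^\perp}g(v+b)\dd b\dd a .
\end{equation}
The measure $|a|^{-1}\dd b\dd a$ on $\{a\perp b\}$ is symmetric in $a$ and $b$. Estimates of the following type are known \cite{Ark,GMM}. We prove the form that we need.

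\begin{lemma}\label{lemQ}
One has
\begin{gather}
\|Q^+(f,g)\|_*+\|Q(f,g)\|_*\le C\|f\|\|g\|,\label{bil}\\
\|Q^+(f,g)\|_*\le C(|f|_1\|g\|+|g|_1\|f\|)\quad\text{if }\gamma=0,\label{tame}\\
\int|Q^+(f,f)|\dd v_2\dd v_3\le2\pi|f|_1^2 .\label{marg}
\end{gather}
Moreover, there are $\lambda<1$ and $R$ such that
\begin{gather}
w\big(2Q^+(M,w^{-1})+M\nu[w^{-1}]\big)\le\lambda\nu\quad\text{for }|v|\ge R,\label{tail}\\
w|Kf|\le\nu\,(\lambda\|f\|+C|f|_1)\quad\text{for all }v.\label{Kest}
\end{gather}
\end{lemma}

\begin{proof}
If $a\perp b$, then $|v+a|^2+|v+b|^2\ge|v|^2$. So, after exchanging $a$ and $b$ if necessary, either $|b|\le\min(|a|,\jv/2)$, or $|a|\ge\jv/2$ and $|v+b|\ge|v|/\sqrt2$. For fixed $a$, the integral of $\langle v+b\rangle^{-k}$ over the first set is at most $C\jv^{-k}\min(|a|,\jv)^2$. Over the second it is at most $C\jv^{2-k}$. Both bounds are at most $C|a|\jv^{1-k}$, which proves \eqref{tame}. Since $|v|^2\le|v'|^2+|v_*'|^2$, \eqref{bil} follows. For uniformly distributed $\mathbf e$, the component $v_1'$ is uniform on an interval of length $|v-v_*|$. This gives \eqref{marg}.

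The plane through $v$ orthogonal to $v-p$ has distance $s$ from the origin, where $|v|^2-|p|^2\le s^2\le|v|^2$. Regarding $w$ as a function of $|v|$, we have $w(v)\le w(s)w(p)$ and
\[
2Q^+(M,w^{-1})(v)=8\pi\int\frac{M(p)}{|v-p|}\int_s^\infty\frac{t\dd t}{w(t)}\dd p .
\]
If $\gamma>0$, the inner integral is at most $1/(2\gamma w(s))$, so $wQ^+(M,w^{-1})$ is bounded. If $\gamma=0$, it equals $\langle s\rangle^{2-k}/(k-2)$. The region $|p|\ge|v|/2$ is negligible, and dominated convergence gives $2wQ^+(M,w^{-1})/\nu\to4/(k-2)<1$ as $|v|\to\infty$. This proves \eqref{tail}. For $|v|\le R$ and any $\eta>0$,
\[
|Kf|\le C\int(|v-p|^{-1}+\langle p\rangle)|f(p)|\dd p\le\eta\|f\|+C_\eta|f|_1 ,
\]
and \eqref{Kest} follows.
\end{proof}

Put $K_>=\mathbf 1_{|v|\ge R}K$ and $K_<=K-K_>$. Suppose that $v_1\partial_yf+af=g$ on an interval, with $a(y,v)\ge c\jv$. Let $\phi(y)>0$ satisfy $|\phi'|\le2\sigma\phi$, with $\sigma$ small. Integration along characteristics gives, for each $v$,
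\begin{equation}\label{transport}
\sup_y\phi|f|\le(\phi|f|)(\text{entry point})+(1+C\sigma)\sup_y\phi|g|/a .
\end{equation}
By \eqref{tail} and iteration, the equation
\begin{equation}\label{tailpb}
v_1\partial_yf+\nu f-K_>f=g
\end{equation}
with given incoming data has a unique solution with $\sup_y\|f\|<\infty$. It satisfies
\begin{equation}\label{tailest}
\sup_y\phi\big(\|f\|+\|v_1\partial_yf\|_*\big)\le C\sup_y\phi\|g\|_*+C\sum_i\phi(y_i)\|f(y_i)\|_\inc .
\end{equation}
Here $M$ may depend on $y$.

If $1/(4\theta)<\gamma<1/(2\theta)$, then $\|\CL_M^{-1}g\|\le C\|g\|_*$ for microscopic $g$. Indeed, \eqref{gap} gives a solution $f\in L^2_M$, the function $K_<f$ is bounded, and for large $R$ the operator $\nu^{-1}K_>$ is a contraction in both norms. The class of microscopic functions does not depend on $M$, so $\CL_M^{-1}$ depends smoothly on $M$ in these norms. Increasing $\gamma$ locally, we see that the Chapman--Enskog functions used below are smooth in their parameters, in the norm $\|\cdot\|$, whenever $2\gamma\theta<1$.

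\subsection{Entropy flux and entropy production}
Let $\mathrm d\beta=\frac12|v-v_*|\dd\mathbf e\dd v_*\dd v$ and $\Delta(a,b)=(a-b)\log(a/b)$. For $0\le F\not\equiv0$ with $\jv F\in L^1$, define
\begin{gather*}
\rho=\int F\dd v,\qquad u=\frac1\rho\int vF\dd v,\qquad V=\frac1{\rho^2}\iint|v-v_*|FF_*\dd v\dd v_*,\\
D=\frac14\int\Delta(FF_*,F'F_*')\dd\beta,\qquad\fd=\Big(\frac D{\rho^2V}\Big)^{1/2}.
\end{gather*}
Let $M[F]$ be the Maxwellian with the same $(\rho,u,V)$ as $F$. Its temperature is $\pi V^2/16$. The Jensen and triangle inequalities give
\begin{equation}\label{elem}
\int|v-u|F\dd v\le\rho V,\qquad\pi\rho\max(V,2|v-u|)\le\nu[F]\le2\pi\rho(V+|v-u|).
\end{equation}
Since $\Delta(a,b)\ge4(\sqrt a-\sqrt b)^2$, we also have
\begin{equation}\label{QD}
\int\big(\sqrt{FF_*}-\sqrt{F'F_*'}\big)^2\dd\beta\le D,\qquad|Q(F,F)|_1\le C\rho^2V\fd .
\end{equation}

\begin{lemma}\label{lemD}
There is an absolute constant $C$ such that every such $F$ satisfies
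\begin{align}
\int|v-u|\log\Big\langle\frac{v-u}V\Big\rangle F\dd v&\le C\rho V(1+\fd^2),\label{D1}\\
\int(V+|v-u|)\,|F-M[F]|\dd v&\le C\rho V\fd,\label{D2}\\
\Big|\int v_1F\log F\dd v\Big|&\le C\rho V(\fd+\fd^2)\qquad\text{if }u_1=0.\label{D3}
\end{align}
\end{lemma}

\begin{proof}
The statements are invariant under the substitution $F=\rho V^{-3}\tilde F((v-u)/V)$. So assume $\rho=V=1$, $u=0$ and $D=\fd^2<\infty$. Then $\nu[F]\sim\jv$ and $\int_{|v|\le2}F\ge1/2$ by \eqref{elem}, and $M_\circ=M[F]$ is a fixed Maxwellian.

\emph{Step 1: logarithmic moments.} For $\Omega\subset\R^3$, put $m_\Omega=\int_\Omega\jv F\le2$ and
\[
\mathcal A_\Omega=\{(v,v_*,\mathbf e):\ v\in\Omega,\ |v|\ge12,\ |v_*|\le2,\ |\mathbf e\cdot(v-v_*)|\le|v-v_*|/2\}.
\]
On $\mathcal A_\Omega$, both $|v'-v_*|$ and $|v_*'-v_*|$ are at least $|v-v_*|/2$. Hence $|v'|,|v_*'|\ge|v|/4$, and
\begin{equation}\label{A1}
\int_{\mathcal A_\Omega}|v||f'g_*'|\dd\beta\le C|vf|_1|vg|_1 .
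\end{equation}
Young's inequality gives $a\log s\le\Delta(a,b)+bs$ for $s\ge1$. Take $a=FF_*$, $b=F'F_*'$ and $s=|v|$, and integrate over $\mathcal A_\Omega$. This yields
\begin{equation}\label{A2}
\int_\Omega\jv F\log\jv\le C\Big(D+m_\Omega+\int_{\mathcal A_\Omega}|v|F'F_*'\dd\beta\Big).
\end{equation}

Next let $\mathcal Eg(t,X)=\int e^{\mathrm i(X\cdot v+t|v|^2)}g\dd v$. The Strichartz inequality \cite{Str} states that $\|\mathcal Eg\|_{L^{10/3}(\R^4)}\le C|g|_2$. Interpolation with $\|\mathcal Eg\|_{L^\infty}\le|g|_1$ gives $\|\mathcal Eg\|_{L^4}\le C|g|_{12/7}$. Up to a constant, $\beta$ is the product of the Dirac measures expressing conservation of momentum and energy. By Plancherel's theorem (compare \cite{Fos}),
\begin{equation}\label{Stri}
\int g_1(v)g_2(v_*)g_3(v')g_4(v_*')\dd\beta=c\int_{\R^4}\mathcal Eg_1\,\mathcal Eg_2\,\overline{\mathcal Eg_3\,\mathcal Eg_4}\le C\prod_l|g_l|_{12/7}
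\end{equation}
for $g_l\ge0$. Distinguishing the cases $b\le a^{6/7}$ and $b>a^{6/7}$, one finds
\[
a\log^+a\le C\big(\Delta(a,b)+(ab)^{7/12}+a\big).
\]
Integrate this over $\{v\in\Omega\}$, with the same $a,b$ as before. Apply \eqref{Stri} with $g_1=\mathbf 1_\Omega F^{7/12}$ and $g_2=g_3=g_4=F^{7/12}$. Since $\log^+F\le\log^+(FF_*)+\log^-F_*$, we get
\begin{equation}\label{A3}
\int_\Omega\jv F\log^+F\le C\Big(D+m_\Omega^{7/12}+m_\Omega\int_{\R^3}\jv F\log^-F\Big).
\end{equation}
Finally, $F\log^-F\le10F\log\jv+C\jv^{-5}$. So \eqref{A1}, \eqref{A2} and \eqref{A3} with $\Omega=\R^3$ give
\begin{equation}\label{A4}
\int\jv F\big(\log\jv+|\log F|\big)\le C(1+D).
\end{equation}
This proves \eqref{D1}, and also \eqref{D3} when $D\ge1$.

\emph{Step 2: distance to equilibrium.} We claim that
\begin{equation}\label{Hell}
\int\jv\big(\sqrt F-\sqrt{M_\circ}\big)^2\le CD .
\end{equation}
This implies \eqref{D2}, and it needs proof only for small $D$. We combine the compactness argument of Lions \cite{Lions} with a local estimate, in the manner of \cite{BiEg}.

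Let $F_j$ be normalized as above, with $D(F_j)\to0$. By \eqref{A4}, the truncation $F_j^A=F_j\mathbf 1_{\{F_j\le A,\,|v|\le A\}}$ is within $C/\log A$ of $F_j$ in $L^1(\jv\dd v)$. The regularity theorem for the gain term \cite{BD} gives $\|Q^+(f,f)\|_{H^1}\le C_A|f|_2^2$ for $f$ supported in $\{|v|\le A\}$. Thus the functions $Q^+(F_j^A,F_j^A)$, which are supported in $\{|v|\le2A\}$, are precompact in $L^1$. So are $Q^+(F_j,F_j)$ and, by \eqref{QD}, $F_j\nu[F_j]$. The functions $\nu[F_j]\sim\jv$ are uniformly Lipschitz, so $F_j$ is precompact in $L^1(\jv\dd v)$. Any limit is normalized and has $D=0$ by Fatou's lemma. It is therefore a Maxwellian (see \cite{Vil}), and $F_j\to M_\circ$.

For small $D$, let $M$ minimize $|\sqrt F-\sqrt M|_2$ among Maxwellians near $M_\circ$, and put $h=\sqrt F-\sqrt M$. Then $h\sqrt M$ is microscopic, and $s^2=\int\jv h^2$ tends to zero with $D$. With $\varphi=h/\sqrt M$,
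\[
\sqrt{FF_*}-\sqrt{F'F_*'}=\sqrt{MM_*}\,(\varphi+\varphi_*-\varphi'-\varphi_*')+hh_*-h'h_*' .
\]
The first term on the right has squared $L^2(\beta)$ norm $4(\CL_M(h\sqrt M),h\sqrt M)_M$. By \eqref{gap} and \eqref{QD}, $\sqrt D\ge cs-Cs^2$, so $s\le C\sqrt D$. The functionals $(\rho,u,V)$ are locally Lipschitz on $L^1(\jv\dd v)$. Hence the parameters of $M$ and $M_\circ$ differ by $O(\sqrt D)$, and \eqref{Hell} follows.

\emph{Step 3: the flux when $D\le1$.} Now let $h=\sqrt F-\sqrt{M_\circ}$. Fix $A\ge1$ with $4M_\circ\le A\jv^{-6}$, and take $\Omega=\{F>A\jv^{-6}\}$. Outside $\Omega$, the mean value theorem for $t\mapsto t^2\log t^2$ gives
\[
|F\log F-M_\circ\log M_\circ|\le C|h|\jv^{-5/2}.
\]
The integral of the right side against $|v_1|$ is $O(\sqrt D)$ by \eqref{Hell}. On $\Omega$ we have $\sqrt{M_\circ}\le h$ and $F\le4h^2$. Therefore $m_\Omega\le CD$ and $\int_\Omega\jv^3M_\circ\le C\sqrt D$. By \eqref{A1}, \eqref{D2} and the identity $M_\circ'M_{\circ*}'=M_\circ M_{\circ*}$,
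\[
\int_{\mathcal A_\Omega}|v|F'F_*'\dd\beta\le C\sqrt D+C\int_\Omega\jv^2M_\circ\le C\sqrt D .
\]
On $\Omega$ we also have $\log^-F\le6\log\jv$. So \eqref{A2}, \eqref{A3} and \eqref{A4} give $\int_\Omega\jv F|\log F|\le C\sqrt D$. Since $\int v_1M_\circ\log M_\circ=0$, this proves \eqref{D3}.
\end{proof}

\section{Approximate solutions}\label{s3}

\subsection{Steady Navier--Stokes equations}
No symmetry is imposed on solutions, so we must allow tangential velocities $u=(0,u_2,u_3)$. Define
\begin{gather*}
\ell(g)=\int\big(v_1,\ v_2\operatorname{sgn}v_1,\ v_3\operatorname{sgn}v_1,\ \operatorname{sgn}v_1\big)g\dd v,\qquad\sz(f)=\ell(v_1f),\\
J(f)=\int v_1\big(v_2,v_3,|v|^2/2\big)f\dd v .
\end{gather*}
A Maxwellian with $u_1=0$ has $\sz=(P,nu_2,nu_3,n)$, where $P=\rho\theta$ and $n=P\sqrt{2/(\pi\theta)}$. We may therefore label these Maxwellians as $M_z$, $z\in(0,\infty)\times\R^2\times(0,\infty)$, so that $\sz(M_z)=z$. Their fluxes are $(0,P,0,0,0)$. Denote differentiation in $z$ by $d$, and put
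\[
\CL_z=\CL_{M_z},\qquad T_z=dM_z(\R^4),\qquad\Pi_zf=f-dM_z(\sz(f)).
\]
The space $T_z$ consists of the elements of $\operatorname{Ker}\CL_z$ with zero mass flux. They are even in $v_1$, and $\Pi_z$ annihilates them.

Let $b\in\{0\}\times\R^3$ correspond to a variation $(\dot u,\dot\theta)$ at constant pressure. Then $v_1dM_z(b)$ is microscopic. The Chapman--Enskog formulas give
\[
J\big(\CL_z^{-1}(v_1dM_z(b))\big)=\big(\iota\dot u,\ \kappa\dot\theta+\iota u\cdot\dot u\big),
\]
where $\iota=\bar\iota\sqrt\theta>0$ is the viscosity. This is an invertible function of $b$. Hence there are linear maps $j\mapsto\Lambda_zj\in\{0\}\times\R^3$ and $j\mapsto\BG_zj$ on $\R^3$, smooth in $z$, such that
\begin{equation}\label{CEz}
v_1dM_z(\Lambda_zj)+\CL_z\BG_zj=0,\qquad J(\BG_zj)=j .
\end{equation}
The function $\BG_zj$ is microscopic and odd in $v_1$, so $\sz(\BG_zj)=0$. With $j=(\tau,q)\in\R^2\times\R$, the equation $z'=\Lambda_zj$ is the CNS system
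\begin{equation}\label{ODE}
P'=0,\qquad\iota(\theta)u'=-\tau,\qquad\kappa(\theta)\theta'=u\cdot\tau-q .
\end{equation}
Let $(z^0(x),j^0)$ be its solution with
\[
u^0=0,\qquad\theta^0(x)=\big((1-x)\theta_0^{3/2}+x\theta_1^{3/2}\big)^{2/3},\qquad P^0\int_0^1\frac{\mathrm dx}{\theta^0}=1 .
\]

\begin{lemma}\label{lemNS}
For small $\vep$, problem \eqref{NS}, \eqref{jump} has a unique solution near $(P^0,\theta^0)$. In every $C^m[0,1]$ it satisfies $(P,\theta)=(P^0,\theta^0)+O(\vep\delta)$ and $\theta'=O(\delta)$.
\end{lemma}

\begin{proof}
By \eqref{NS}, $\theta^{3/2}$ is affine, so $(P,\theta)$ is a smooth function of $s_i=\theta(i)$, $i=0,1$. Conditions \eqref{jump} read $s_i=\theta_i+\vep\Phi_i(s_0,s_1)$, where the $\Phi_i$ are smooth and vanish for $s_0=s_1$. The contraction principle applies.
\end{proof}

\subsection{Knudsen layers}
Put $M^{(i)}=M_{[\rho(i),0,\theta_i]}$. By scaling and Lemma \ref{lemMilne}, the layers \eqref{layers} have zero fluxes and satisfy, for small $\sigma$,
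\begin{equation}\label{layerest}
v_1\partial_y\FB_i=2Q(M^{(i)},\FB_i),\qquad\|\FB_i(y)\|\le C\delta e^{-2\sigma|y-y_i|}.
\end{equation}

\subsection{Error terms}
\begin{lemma}\label{lemerr}
The function $F^a$ has zero mass flux and mass $1+O(\delta\vep^2)$. The residual $\mathcal R=v_1\partial_yF^a-Q(F^a,F^a)$ is microscopic, and $\|\mathcal R\|_*\le C\delta\vep^2\omega$. The incoming part of $F^a(y_i)$ is a multiple of $\mu_i$ plus a function $r_i^a$ with $\|r^a_i\|_\inc\le C\delta\vep^2$.
\end{lemma}

\begin{proof}
The functions $G$, $F_2$ and $\partial_xF_2$ have norm $O(\delta)$. All fluxes of $F_2$ vanish, because $F_2$ is even in $v_1$ and $\int v_1^2F_2=0$. With \eqref{layerest}, this gives the first assertion and shows that $\mathcal R$ is microscopic. Put $\FB=\FB_0+\FB_1$. By \eqref{CE} and \eqref{layerest},
\begin{align*}
\mathcal R={}&\vep^3\big(v_1\partial_xF_2-Q(2G+\vep F_2,F_2)\big)-\vep^2Q(2G+2\vep F_2+\FB,\FB)\\
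&-2\vep\sum_iQ(\CM-M^{(i)},\FB_i).
\end{align*}
Since $\|\CM-M^{(i)}\|\le C\vep(1+|y-y_i|)$, the bound on $\mathcal R$ follows from \eqref{bil}.

Let $s=c_T\theta'(0)/\rho(0)$, so that $\theta(0)=\theta_0+\vep s$. At $x=0$ and for $v_1>0$, modulo multiples of $\mu_0$,
\[
\FB_0\equiv\theta'(0)\CG_{\theta_0}-s\,\partial_\vartheta M_{[\rho(0),0,\vartheta]}\big|_{\vartheta=\theta_0}.
\]
Taylor's formula therefore gives $F^a\equiv\vep^2\Psi+O(\delta\vep^3)$ there, where
\begin{equation}\label{Psi}
\Psi=\Big(\frac{s^2}2\partial_\vartheta^2M_{[\rho(0),0,\vartheta]}-s\theta'(0)\partial_\vartheta\CG_\vartheta\Big)\Big|_{\vartheta=\theta_0}+F_2(0)=O(\delta).
\end{equation}
The other wall is obtained by reflection.
\end{proof}

\section{Linear problem}\label{s4}

We linearize around a class of functions large enough to contain all nonnegative solutions. Call $\bar F(y,v)$ \emph{admissible}, with constants $(A,\sigma)$, if there is a Lipschitz curve $\bar z(y)$ such that
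\begin{equation}\label{adm}
|\bar z(y)-z^0(\vep y)|\le A\vep,\qquad|\partial_y\bar z-\vep\Lambda_{\bar z}j^0|+\|\bar F-M_{\bar z}-\vep\BG_{\bar z}j^0\|\le A\vep\omega(y).
\end{equation}
Decreasing $\sigma$ preserves this property. By Lemma \ref{lemNS} and \eqref{layerest}, $F^a$ is admissible with $M_{\bar z}=\CM$. Consider the following problem for $f$ and two real numbers $c_0,c_1$:
\begin{equation}\label{lin}
\left\{\begin{aligned}
&v_1\partial_yf-2Q(\bar F,f)=g,\qquad0<y<L,\\
&f(y_i)=c_i\mu_i+r_i\quad\text{for incoming }v,\\
&\int v_1f\dd v=0,\qquad\vep\int_0^L\!\!\int f\dd v\dd y=m .
\end{aligned}\right.
\end{equation}

\begin{proposition}\label{proplin}
Fix $A$ and a sufficiently small $\sigma>0$. Let $\vep$ be small, $\bar F$ admissible and $g$ microscopic, with
\[
E=\sup_y\frac{\|g\|_*}\omega+\|r_0\|_\inc+\|r_1\|_\inc+|m|<\infty .
\]
Then \eqref{lin} has a unique solution with $\sup_y\|f\|<\infty$, and
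\[
\sup_y\Big(\|f\|+\frac{\|\Pi_{\bar z}f\|}\omega\Big)\le CE .
\]
\end{proposition}

\subsection{Constant coefficients}
\begin{lemma}\label{lemconst}
Let $z$ be a constant in a compact set on which $2\gamma\theta<1$. Let $L\ge1$, and let $\sigma$ be small. Suppose that $\sup_y(\|f\|+\|g\|_*)<\infty$, that $g$ is microscopic, and that
\[
v_1\partial_yf+\CL_zf=g\quad\text{on }(0,L),\qquad\int v_1f\dd v=0 .
\]
Put $j=J(f)$, which is constant. Then for every $y_*\in[0,L]$, with $\phi(y)=e^{-2\sigma|y-y_*|}$,
\[
\|\Pi_zf(y_*)-\BG_zj\|\le C\sup_y\phi\|g\|_*+C\sum_i\phi(y_i)\Big(|j|+\min_{t\in T_z}\|f(y_i)-t\|_\inc\Big).
\]
The constant is independent of $L$ and $y_*$.
\end{lemma}

\begin{proof}
Write $M=M_z$. By \eqref{CEz}, $\BG_zj+y\,dM_z(\Lambda_zj)+cM$ solves the homogeneous equation for every $c\in\R$. Subtracting such a function, we may assume that all five fluxes of $f$ vanish. Let $t_i$ attain the minima, and let $S$ denote the right side of the asserted inequality with $C=1$ and $j=0$.

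\emph{Step 1: large velocities.} Choose $\tilde\gamma$ with $\max(\gamma,1/(4\theta))<\tilde\gamma<1/(2\theta)$. Choose $R$ so that \eqref{tail} holds for both $\gamma$ and $\tilde\gamma$. Finitely many such choices cover the compact set. Let $f_1$ solve \eqref{tailpb} with source $g$ and incoming data $f(y_i)-t_i$. By \eqref{tailest},
\[
\phi\big(\|f_1\|+\|v_1\partial_yf_1\|_*\big)\le CS .
\]
The difference $f-f_1$ solves \eqref{tailpb} with source $K_<f$ and incoming data $t_i$. That problem is uniquely solvable for both weights. Hence $f-f_1=O(e^{-\tilde\gamma|v|^2})$, which justifies the computations in $L^2_M$ below.

Let $J_\alpha$, $1\le\alpha\le5$, be the five fluxes. Fix bounded, compactly supported functions $\chi_\alpha(v)$ dual to them, and set
\[
h=f-f_1+\sum_\alpha J_\alpha(f_1)\chi_\alpha .
\]
All fluxes of $h$ vanish, and $\phi\|f-h\|\le CS$. Moreover,
\[
v_1\partial_yh+\CL_zh=g_1:=K_<f_1+\sum_\alpha\big(\partial_yJ_\alpha(f_1)\,v_1\chi_\alpha+J_\alpha(f_1)\CL_z\chi_\alpha\big).
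\]
The source $g_1$ is microscopic, since $h$ has constant fluxes. As $k>6$, we have $|\partial_yJ_\alpha(f_1)|\le C\|v_1\partial_yf_1\|_*$. Hence $\phi^2(g_1,g_1)_M\le CS^2$.

\emph{Step 2: $L^2$ estimate.} The mass flux of $h$ vanishes, so $\mathbb P_Mh\in T_z$. For $t\in T_z$ we have $(v_1t,h)_M=(v_1t,t)_M=0$, and therefore
\[
(v_1h,h)_M=(v_1(h-t),h-t)_M .
\]
Multiply the equation by $\phi^2h/M$ and integrate. Use the last identity with $t=\mathbb P_Mh$ in the term containing $(\phi^2)'$, and with $t=t_i$ at the walls. For small $\sigma$, the former term is absorbed by \eqref{gap}. On incoming velocities, $h-t_i=\sum J_\alpha(f_1)\chi_\alpha$. With $h^\perp=(I-\mathbb P_M)h$, we obtain
\begin{equation}\label{energy}
\int_0^L\phi^2(\jv h^\perp,h^\perp)_M\dd y+\sum_i\phi^2(y_i)\int|v_1|\frac{(h(y_i)-t_i)^2}M\dd v\le CS^2 .
\end{equation}
Let $p=\Pi_zf$. Then $p=\Pi_zh^\perp+\Pi_z(f-h)$. At a wall, $p=f-t_i-dM_z(\sz(h-t_i)+\sz(f-h))$. So \eqref{energy} gives
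\begin{equation}\label{pL1}
\phi(y)\int_{|y'-y|\le1}|p(y')|_1\dd y'\le CS,\qquad\phi(y_i)\|p(y_i)\|_\inc\le CS .
\end{equation}

\emph{Step 3: weighted $L^\infty$ estimate.} Since $\partial_y\sz(f)=\ell(g-\CL_zp)$,
\[
v_1\partial_yp+\nu p=Kp+g-v_1dM_z\big(\ell(g-\CL_zp)\big).
\]
The weak form of $Q$ gives $|\ell(\CL_zp)|\le C|\jv^2p|_1\le\eta\|p\|+C_\eta|p|_1$ for any $\eta>0$. Put $X=\sup\phi\|p\|$. By \eqref{Kest}, \eqref{transport} and \eqref{pL1},
\[
X\le CS+C\sup\phi|p|_1,\qquad\phi\|v_1\partial_yp\|_*\le C(X+S).
\]
Split $|p(y)|_1$ at $|v_1|=\eta$. For $|v_1|>\eta$, compare $p(y)$ with its mean over an interval of length $\eta^2$ containing $y$. By \eqref{pL1},
\[
\phi|p|_1\le C\eta(X+S)+C\eta^{-2}S .
\]
For small $\eta$ this gives $X\le CS$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{proplin}}
We first estimate a given solution. Let $b=\sz(f)$ and $j=J(f)$. Both $j$ and the first component of $b$ are constant. With all coefficients evaluated at $\bar z(y)$, define $W$, $h$ and $\xi$ by
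\[
W=\vep\,d\BG(b)j^0+\BG j,\qquad f=dM(b)+W+h,\qquad\partial_yb=\vep\,d\Lambda(b)j^0+\Lambda j+\xi .
\]
Then $\sz(h)=0$, all fluxes of $h$ vanish, and the first component of $\xi$ is zero. Put
\[
N=\sup|b|+|j|/\vep,\qquad X=\sup\frac{\|h\|+|\xi|}\omega,\qquad Y=E+\vep N+\vep X .
\]
These numbers are finite. We have $\|W\|\le C\vep N$ and $\|\partial_yW\|\le C\vep(\vep N+|\xi|)$.

At $y_i$, the function $dM(b)-c_i\mu_i$ is even in $v_1$, and its incoming part is $r_i-W-h$. Applying $\sz$ gives
\begin{equation}\label{bwall}
|b(y_i)-c_i\sz(\mu_i)|\le C(E+\vep N+X),\qquad|c_i|\le C(E+N+X).
\end{equation}

\emph{Step 1: the kinetic part.} Differentiating \eqref{CEz} in $z$ yields
\[
v_1d^2M(b,\Lambda j^0)+v_1dM\big(d\Lambda(b)j^0\big)+\CL\,d\BG(b)j^0=2Q\big(dM(b),\BG j^0\big).
\]
With this identity and \eqref{CEz}, the equation for $f$ becomes
\begin{equation}\label{heq}
\begin{aligned}
v_1\partial_yh+\CL_{\bar z}h+v_1dM(\xi)={}&g-v_1\partial_yW-v_1d^2M\big(b,\partial_y\bar z-\vep\Lambda j^0\big)\\
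&+2Q\big(\bar F-M-\vep\BG j^0,dM(b)\big)+2Q(\bar F-M,W+h).
\end{aligned}
\end{equation}
By \eqref{adm}, the right side is at most $C\omega Y$ in the norm $\|\cdot\|_*$. Applying $\ell$ to \eqref{heq} gives $|\xi|\le C\|h\|+C\omega Y$.

Fix $y_*$, put $z_*=\bar z(y_*)$, and set
\[
\tilde f=h+dM_{z_*}\Big(\int_{y_*}^y\xi\Big).
\]
All fluxes of $\tilde f$ vanish, and $\Pi_{z_*}\tilde f=h$. In particular, $\tilde g=v_1\partial_y\tilde f+\CL_{z_*}\tilde f$ is microscopic. Since $|\bar z(y)-z_*|\le C\vep|y-y_*|$, \eqref{heq} gives
\[
\|\tilde g(y)\|_*\le C(1+|y-y_*|)\omega(y)Y .
\]
Modulo $T_{z_*}$, the incoming part of $\tilde f(y_i)$ is $r_i-W+c_i\mu_i-dM_{\bar z(y_i)}(b)$. Here $\mu_i\in T_{z^0(i)}$, and both $z^0(i)$ and $\bar z(y_i)$ lie within $C\vep(1+|y_i-y_*|)$ of $z_*$. By \eqref{bwall},
\[
\min_{t\in T_{z_*}}\|\tilde f(y_i)-t\|_\inc\le C(1+|y_i-y_*|)Y .
\]
Now $\omega(y)\le e^{\sigma|y-y_*|}\omega(y_*)$ and $\omega(y_i)\ge1$. Lemma \ref{lemconst} therefore gives $\|h(y_*)\|\le C\omega(y_*)Y$. Thus $X\le CY$, and for small $\vep$,
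\begin{equation}\label{Xest}
X\le C(E+\vep N).
\end{equation}

\emph{Step 2: the fluid part.} Regard $b$ as a function of $x$. Since $\int_0^L\omega\dd y\le C$, it follows from \eqref{adm}, \eqref{lin}, \eqref{bwall} and \eqref{Xest} that
\[
\partial_xb=d\Lambda_{z^0}(b)j^0+\Lambda_{z^0}(j/\vep),\qquad b|_{x=i}\in\R z^0(i),\qquad\int_0^1\!\!\int dM_{z^0}(b)\dd v\dd x=0,
\]
up to errors $O(E+\vep N)$. The error in the differential equation is measured in $L^1(0,1)$. In the variables of \eqref{ODE}, the system without errors is
\begin{gather*}
\dot P'=0,\qquad\iota(\theta^0)\dot u'=-\dot\tau,\qquad(\kappa(\theta^0)\dot\theta)'=-\dot q,\\
\dot u=0,\ \dot\theta=0\ \text{ at }x=0,1,\qquad\int_0^1\Big(\frac{\dot P}{\theta^0}-\frac{P^0\dot\theta}{(\theta^0)^2}\Big)\dd x=0,
\end{gather*}
with constants $\dot\tau,\dot q$. The boundary conditions force $\dot\tau,\dot u,\dot q,\dot\theta$ to vanish, and then $\dot P=0$. This holds for all $\underline\theta\le\theta_0\le\theta_1\le\overline\theta$. Variation of constants and compactness of this parameter set give $N\le C(E+\vep N)$. Hence $N+X\le CE$. As $\Pi_{\bar z}f=W+h$, the estimate of the proposition follows.

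\emph{Step 3: solvability.} Let $\mathcal W$ be the Banach space with norm $\sup_y(\|f\|+\|v_1\partial_yf\|_*)$. Consider the map
\[
(f,c_0,c_1)\mapsto\Big(v_1\partial_yf-2Q(\bar F,f),\ (f(y_i)-c_i\mu_i)|_\inc,\ \int v_1f(0)\dd v,\ \vep\iint f\Big)
\]
from $\mathcal W\times\R^2$ to the product of the space $\{\sup_y\|g\|_*<\infty\}$, the space of incoming data, and $\R^2$. It differs from
\[
(f,c_0,c_1)\mapsto\big(v_1\partial_yf+\nu f-K_>f-2Q(\bar F-M_{\bar z},f),\ f(y_i)|_\inc,\ c_0,\ c_1\big)
\]
by $K_<$ and an operator of finite rank. The latter map is an isomorphism, by \eqref{tailest} and the bound $\|\bar F-M_{\bar z}\|\le C\vep$.

The operator $K_<$ is compact on $\mathcal W$. Indeed, let $f_l$ be bounded in $\mathcal W$ and tend to zero weak-$*$. For $\varphi\in L^1(w^{-1}\mathrm dv)$, the functions $y\mapsto\int\varphi f_l\dd v$ are equicontinuous, as one sees by cutting $\varphi$ off near $v_1=0$ and near infinity. They therefore tend to zero uniformly. By \eqref{Carl}, the kernels of $K$ at the points $(y,v)$ with $|v|\le R$ form a compact subset of $L^1(w^{-1}\mathrm dv)$. So $K_<f_l\to0$ uniformly.

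The first map is thus Fredholm of index zero. It is injective by Steps 1 and 2, and hence onto. For microscopic $g$ the mass flux is constant, so we obtain a solution of \eqref{lin}.\qed

\section{A priori estimates for large solutions}\label{s5}

In this section $\gamma=0$.

\begin{proposition}\label{propap}
There are $A,\sigma>0$ such that, for small $\vep$, every nonnegative solution of \eqref{BE}--\eqref{mass} is admissible with constants $(A,\sigma)$.
\end{proposition}

Let $F^\vep$ be such a solution. If the incoming data vanished at a wall, the whole trace would vanish there. The constant $\int v_1^2F^\vep\dd v$ would then be zero, contrary to \eqref{mass}. So the incoming data are positive, and $F^\vep>0$.

In Subsections 5.1--5.3 we use the rescaled function $F(y)=aF^\vep(a\vep y)$ on $[0,L]$, where now $L=1/(a\vep)$. We choose $a>0$ so that $n(y)=\int|v_1|F\dd v$ satisfies $n(L)=1$. Then
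\[
v_1\partial_yF=Q(F,F),\qquad\int_0^L\rho\dd y=1/\vep .
\]
The symbols $\rho,u,V,D,\fd$ refer to $F(y)$. We have $u_1=0$, and $n\le\rho V$ by \eqref{elem}. The incoming part of $F(y_i)$ is $\frac12n(y_i)\mu_i$. Let $q=\frac12\int v_1|v|^2F\dd v$ and $H(y)=\int v_1F\log F\dd v$.

\subsection{Entropy flux}
\begin{lemma}\label{lemH}
For small $\vep$,
\[
n\sim1,\qquad\int_0^L|Q(F,F)|_1\dd y\le C,\qquad|q|+\int_0^LD\dd y\le C\vep .
\]
\end{lemma}

\begin{proof}
For almost every $v$ we have $v_1\partial_y(F\log F-F)=Q(F,F)\log F$. The functions $\nu[F]F\log F$ and $Q^+(F,F)\log^+F$ are integrable in $(y,v)$. Integrating the identity in $y$ shows that $Q^+(F,F)\log^-F$ is integrable too. The usual symmetrization is therefore valid, and $H'=-D$.

Jensen's inequality gives the Darroz\`es--Guiraud inequality $(-1)^i\int v_1F\log(F/\mu_i)\dd v\le0$ at $y_i$. Thus
\[
-q/\theta_1\le H(L)\le H(y)\le H(0)\le-q/\theta_0 ,
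\]
and so $q\le0$. If $q=0$, then $D=0$ and $F$ is a constant Maxwellian, which is impossible for $\theta_0\ne\theta_1$. The energy emitted by the hot wall is $\theta_1n(L)$, so $|q|\le\theta_1$. Hence
\begin{equation}\label{Hb}
0<H\sim|q|\le C,\qquad\int_0^LD\dd y\le C|q|,\qquad\int_0^L\frac DH\dd y\le\log\frac{\theta_1}{\theta_0}.
\end{equation}

By \eqref{D2}, there is an absolute $d_0>0$ such that $\rho V\le Cn$ where $\fd\le d_0$. At such points \eqref{D3} gives $H\le Cn\fd$, so $\rho^2V\fd\le CnD/H$. Where $\fd>d_0$, we have $\rho^2V\fd\le CD$. By \eqref{QD}, in both cases
\[
|n'|\le|Q(F,F)|_1\le C(n+H)\frac DH .
\]
Therefore $|(\log(n+H))'|\le CD/H$. By \eqref{Hb}, $n+H\sim1$ and $\int|Q(F,F)|_1\dd y\le C$.

The same two cases of \eqref{D3} give $\rho H\le C(\sqrt{\rho nD}+D)$. Integrating in $y$,
\[
|q|/\vep\le C\big(\sqrt{|q|/\vep}+|q|\big).
\]
So $|q|\le C\vep$ for small $\vep$. Then $H\le C\vep$, and $n\sim1$.
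\end{proof}

\subsection{Density and $L^1$ estimates}
\begin{lemma}\label{lemL1}
For small $\vep$ and every $y_*\in[0,L]$, there is a Maxwellian $M^{y_*}$ with $u_1=0$, belonging to a fixed compact set, such that
\[
|F(y)-M^{y_*}|_1\le C\vep^{1/16}\qquad\text{for }|y-y_*|\le\vep^{-1/8}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the Maxwellians.} Let $\mathcal S=\{y:\fd(y)>\vep^{1/4}\}$. We have $\rho\le C\rho^2V$ and $|Q(F,F)|_1\le4\pi\rho^2V$. So Lemma \ref{lemH} gives
\begin{equation}\label{bad}
\int_{\mathcal S}\big(\rho+\rho^2V+|Q(F,F)|_1\big)\dd y\le C\vep^{-1/2}\int_0^LD\dd y\le C\sqrt\vep .
\end{equation}
In particular $\mathcal S\ne[0,L]$. For $y\notin\mathcal S$, put $M^y=M[F(y)]$. The curve $y\mapsto v_1F(y)$ in $L^1$ has speed $|Q(F,F)|_1$. By \eqref{bad}, for each $y\in\mathcal S$ there is $y'\notin\mathcal S$ with $|v_1(F(y)-F(y'))|_1\le C\sqrt\vep$. Put $M^y=M^{y'}$. Since $\rho V\le Cn\le C$ outside $\mathcal S$, \eqref{D2} gives
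\begin{equation}\label{close}
|v_1(F(y)-M^y)|_1\le C\vep^{1/4}\qquad\text{for all }y .
\end{equation}

Let $M$ range over a compact set of Maxwellians with $u_1=0$. Then the Maxwellians $\tilde M$ with $\tilde u_1=0$ and $|v_1(\tilde M-M)|_1\le\frac12|v_1M|_1$ also lie in a compact set. Otherwise a sequence of them would have $\tilde\theta\to0$, $\tilde\theta\to\infty$ or $|\tilde u|\to\infty$. A subsequence would tend to zero almost everywhere, contradicting Fatou's lemma.

By \eqref{close} and evenness in $v_1$, we have $|v_1(M^L-\mu_1/2)|_1\le C\vep^{1/4}$. By Lemma \ref{lemH}, the curve $v_1F$ can be cut into a bounded number of arcs of length at most $\frac14\min n$. Apply the preceding observation once on each arc, starting from $\mu_1/2$ at $y=L$. It follows that all $M^y$ lie in a fixed compact set. In particular, $\rho\le C$ outside $\mathcal S$.

\emph{Step 2: the density on $\mathcal S$.} By \eqref{close}, $\int_{|v_1|\ge1}|v_1|F\dd v\ge c$. So \eqref{D1} gives $\log\langle1/V\rangle\le C\rho V(1+\fd^2)$. Since $e+\rho\le(e+\rho V)(1+1/V)$ and $\rho V\ge c$, we get $\rho\log(e+\rho)\le C(\rho^2V+D)$. By \eqref{bad},
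\begin{equation}\label{LlogL}
\int_{\mathcal S}\rho\log(e+\rho)\dd y\le C\sqrt\vep .
\end{equation}
By \eqref{elem}, $\nu[F]\ge\pi n\ge\nu_0>0$. Duhamel's formula and \eqref{marg} give
\begin{equation}\label{Duh}
\int F(y,v)\dd v_2\dd v_3\le C+\frac{2\pi}{|v_1|}\int_0^Le^{-\nu_0|y-y'|/|v_1|}\rho(y')^2\dd y' .
\end{equation}
Integrate this over $|v_1|\le1$, and bound the remaining mass by $n$. This gives
\[
\rho(y)\le C+C\int_0^L\psi(|y-y'|)\rho(y')^2\dd y',\qquad\psi(t)=\int_0^1e^{-\nu_0t/s}\frac{\mathrm ds}s .
\]
Here $\psi\in L^1(0,\infty)$ and $\psi(t)\le C\log(2+1/t)$.

Let $\bar\rho=e+\sup\rho$, which is finite. The points $y'\notin\mathcal S$ contribute at most $C$ to the integral. So do the points with $|y-y'|\le\bar\rho^{-3}$. The function $t/\log(e+t)$ is increasing, so by \eqref{LlogL} the remaining points contribute at most
\[
C\log\bar\rho\cdot\frac{\bar\rho}{\log\bar\rho}\int_{\mathcal S}\rho\log(e+\rho)\dd y\le C\sqrt\vep\,\bar\rho .
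\]
Thus $\bar\rho\le C+C\sqrt\vep\,\bar\rho$, and $\bar\rho\le C$. Now \eqref{Duh} gives $\int F\dd v_2\dd v_3\le C$.

\emph{Step 3: conclusion.} Outside $\mathcal S$, \eqref{QD} gives $|Q(F,F)|_1\le C\vep^{1/4}$. With \eqref{bad} and \eqref{close}, this yields $|v_1(F(y)-M^{y_*})|_1\le C\vep^{1/8}$ for $|y-y_*|\le\vep^{-1/8}$. Use this bound where $|v_1|>\vep^{1/16}$, and Step 2 where $|v_1|\le\vep^{1/16}$.
\end{proof}

\subsection{Weighted $L^\infty$ estimate}
\begin{lemma}\label{lemLinf}
As $\vep\to0$, $\sup_y\|F(y)-M^y\|\to0$ uniformly over all nonnegative solutions.
\end{lemma}

\begin{proof}
Fix $y_*$. Put $M=M^{y_*}$, $f=F-M$, $\phi=e^{-2\sigma|y-y_*|}$ and $I=\{y\in[0,L]:|y-y_*|\le\vep^{-1/8}\}$. With $K$ associated with $M$,
\[
v_1\partial_yf+\nu[F]f=Kf+Q^+(f,f).
\]
On $I$ we have $|f|_1=o(1)$. Since the negative part of $f$ is at most $M$, it follows that $\nu[F]\ge(1-o(1))\nu[M]$ on $I$.

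Let $N=1+\sup_{[0,L]}\|F\|$, which is finite, and let $X=\sup_I\phi\|f\|$. At an endpoint of $I$ that is not a wall, $\phi\|f\|=o(1)N$. At a wall, the incoming part of $f$ is the difference of two Maxwellians from a compact set. It is $o(1)$ in $L^1$, hence also in $\|\cdot\|_\inc$. By \eqref{transport}, \eqref{Kest} and \eqref{tame},
\[
X\le o(1)N+(1+C\sigma)(\lambda+o(1))X .
\]
For small $\sigma$, this gives $\|F(y_*)-M^{y_*}\|\le X=o(1)N$, uniformly in $y_*$. Thus $N\le C+o(1)N$, so $N\le C$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{propap}}
By Lemma \ref{lemL1}, $\rho\sim1$. The mean of $\rho$ over $[0,L]$ is $a$, so $a\sim1$. We may therefore return to $a=1$ and $L=1/\vep$, keeping Lemma \ref{lemLinf} and the bound $|q|\le C\vep$. Put
\[
z(y)=\sz(F(y)),\qquad j=(\tau,q)=J(F),\qquad\Gamma=\sup_y\|F-M_{z(y)}\| .
\]
Then $z$ stays in a fixed compact set, $\Gamma=o(1)$ and $|j|\le C\Gamma$. Also $z'=\ell(Q(F,F))=O(\Gamma)$. The incoming part of $F(y_i)$ is that of a multiple $M_{z_i}$ of $\mu_i$. Evenness in $v_1$ gives $|z_i-z(y_i)|\le C\Gamma$.

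Fix $y_*$, and put $z_*=z(y_*)$ and $f=F-M_{z_*}$. Then
\[
v_1\partial_yf+\CL_{z_*}f=Q(f,f),\qquad\|f(y)\|\le C(1+|y-y_*|)\Gamma,\qquad\Pi_{z_*}f(y_*)=f(y_*).
\]
The incoming value $M_{z_i}-M_{z_*}$ is within $C(1+|y_i-y_*|)^2\Gamma^2$ of $T_{z_*}$. Lemma \ref{lemconst}, applied at every $y_*$, gives
\[
\|F-M_z-\BG_zj\|\le C\Gamma^2+C|j|e^{-\sigma\min(y,L-y)} .
\]
Hence $\Gamma\le C|j|$. By \eqref{CEz}, $\ell(\CL_z\BG_zj)=-\Lambda_zj$. Using $z'=\ell(Q(F,F))$ again, we conclude that
\begin{equation}\label{fluid}
\|F-M_z-\BG_zj\|+|z'-\Lambda_zj|\le C|j|\big(|j|+e^{-\sigma\min(y,L-y)}\big).
\end{equation}

Thus the parameters $(P,u,\theta)$ of $M_z$ satisfy \eqref{ODE}, in the variable $y$, with an error of this size. At $y_i$ we have $u=O(|j|)$ and $\theta=\theta_i+O(|j|)$. Integrating the equation for $u'$ over $[0,L]$ gives $|\tau|\le C|j|(|j|+\vep)$. Since $|j|=o(1)$ and $|q|\le C\vep$, it follows that $j=O(\vep)$, $\tau=O(\vep^2)$ and $u=O(\vep)$. The equation for $\theta$ then gives
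\[
\tfrac23\bar\kappa\big(\theta(y)^{3/2}-\theta_0^{3/2}\big)=-qy+O(\vep).
\]
Taking $y=L$, we find $j=\vep j^0+O(\vep^2)$, and then $\theta=\theta^0(\vep y)+O(\vep)$. The pressure $P$ is constant, and \eqref{mass} gives $P=P^0+O(\vep)$. Together with \eqref{fluid}, this is \eqref{adm}.\qed

\section{Justification of the expansion}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Existence and \eqref{est}.} Given $\hat f$, let $f$ solve \eqref{lin} with
\[
\bar F=F^a,\qquad g=Q(\hat f,\hat f)-\mathcal R,\qquad r_i=-r_i^a,\qquad m=1-\int_0^1\!\!\int F^a\dd v\dd x .
\]
Since $\omega\ge\vep$, Proposition \ref{proplin}, Lemma \ref{lemerr} and \eqref{bil} give
\[
\sup_y\Big(\|f\|+\frac{\|\Pi_{\bar z}f\|}\omega\Big)\le C_1\delta\vep^2+C\vep^{-1}\sup_y\|\hat f\|^2 .
\]
For small $\vep$, the map $\hat f\mapsto f$ preserves the ball $\sup_y\|f\|\le2C_1\delta\vep^2$. By the same estimates, its Lipschitz constant there is $O(\vep)$. The fixed point gives a solution $F^\vep=F^a+f$ of \eqref{BE}--\eqref{mass}. As $(I-\mathbb P_\CM)f=(I-\mathbb P_\CM)\Pi_{\bar z}f$, estimate \eqref{est} holds.

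\emph{Nonnegativity.} Let $F_\pm$ be the positive and negative parts of $F=F^\vep$. Since $\|F-\CM\|\le C\vep$, we have $F>0$ for $|v|\le R$. In particular, the incoming data are positive. Moreover,
\[
v_1\partial_yF+\nu[F]F\ge-2Q^+(F_+,F_-),\qquad F_+\le\CM+C\vep w^{-1},\qquad\nu[F]\ge(1-C\vep)\nu[\CM].
\]
For $|v|\ge R$, integrate along characteristics and use \eqref{tail} and \eqref{bil}. This gives $\sup_y\|F_-\|\le(\lambda+C\vep)\sup_y\|F_-\|$, so $F_-=0$.

\emph{Uniqueness.} Take $\gamma=0$, and let $F^1,F^2$ be nonnegative solutions. By Proposition \ref{propap} they are admissible, with curves $z^1,z^2$ satisfying $|z^1-z^2|\le C\vep$. Put $\bar F=\frac12(F^1+F^2)$ and $\bar z=\frac12(z^1+z^2)$. Since $\frac12(M_{z^1}+M_{z^2})=M_{\bar z}+O(\vep^2)$, the function $\bar F$ is admissible with a larger fixed constant. The difference $F^1-F^2$ solves \eqref{lin} with zero data. It vanishes by Proposition \ref{proplin}.

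\emph{Optimality.} Suppose that $\sup_x\|F_R\|\to0$ along a sequence $\vep\to0$. By \eqref{BC} and the proof of Lemma \ref{lemerr}, the limit $\Psi^0$ of \eqref{Psi} is then a multiple of $\mu_0$ on $\{v_1>0\}$.

The first term of \eqref{Psi} is radial, and the second is $v_1$ times a radial function. The operators $Q$, $\mathbb P_\CM$ and $\CL_\CM^{-1}$ commute with $O(3)$. So, by \eqref{CE}, $F_2$ is the $(1,1)$ entry of an equivariant symmetric tensor field, and has the form $A_0(|v|)+A_2(|v|)v_1^2$. On each sphere $|v|=\mathrm{const}$, $\Psi^0$ is therefore a quadratic polynomial in $v_1$ which is constant for $v_1>0$. Its linear term must vanish. Hence $s\theta'(0)\partial_\vartheta\CG_\vartheta|_{\vartheta=\theta_0}$ is zero in the limit. But the energy flux of this function tends to
\[
c_T\frac{\theta_0}{P^0}\big((\theta^0)'(0)\big)^2\kappa'(\theta_0)>0 .
\]
This contradiction proves (iii).
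\end{proof}

\section{Appendix}

We use the following result on the Milne problem. It is due to \cite{BCN,Wu} and is stated in this form in \cite[Lemma 6.1]{DLYZ}.

\begin{lemma}\label{lemMilne}
Let $k>3$ and $1/4\le\gamma<1/2$. For any incoming datum with $\|\CG\|_\inc<\infty$, problem \eqref{Milne} has a unique solution converging to an element $\CF_\infty$ of $\operatorname{Ker}\CL_\mu$. It satisfies $\|\CF(y)-\CF_\infty\|\le Ce^{-\sigma_0y}\|\CG\|_\inc$ for some $\sigma_0>0$.
\end{lemma}

For our datum $\CG$, symmetry about the $v_1$ axis and the vanishing mass flux give the form of $\CF_\infty$ stated in Subsection 1.3. For completeness we check that $c_T>0$. All inner products below are in $L^2_\mu$.

The fluxes of $\CB=\CF-\CF_\infty$ are constant and tend to zero, so they vanish. Hence $\partial_y(v_1\CB,\CG)=-(\CB,\CL_\mu\CG)=0$, and so $(v_1\CB,\CG)=0$. The function $(v_1\CB,\CB)$ is nonincreasing and tends to zero, so it is nonnegative. Now $Z=\CB(0)+\CF_\infty-\CG$ vanishes for $v_1>0$. It is not identically zero, because its energy flux is $-\bar\kappa$. Using parity in $v_1$,
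\[
0>(v_1Z,Z)=(v_1\CB(0),\CB(0))-2(v_1\CF_\infty,\CG)\ge-2c_T\bar\kappa .
\]

\end{document}
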